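# The local index formula for the q-deformation of every compact simple Lie group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a simply connected compact simple Lie group and $0<q<1$. We prove that the Neshveyev–Tuset Dirac operator on $G_q$ satisfies all hypotheses of the Connes–Moscovici local index theorem, on an algebra stable under holomorphic functional calculus. Its zeta functions are meromorphic, with poles only at integers $\le\dim G$. The largest order of a pole is exactly the rank of $G$. In particular, the dimension spectrum is simple only for $SU_q(2)$.

## 1. Introduction

Let $(\mathcal A,\mathcal H,D)$ be a spectral triple and $\delta=[|D|,\cdot\,]$. The triple is *regular* if all $\delta^k(a)$ and $\delta^k([D,a])$, $a\in\mathcal A$, are bounded. Let $\mathcal B$ be the algebra they generate. The local index theorem [CM, H] requires regularity and a meromorphic continuation of the functions
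$$\zeta_b(s)=\operatorname{Tr}(b|D|^{-s}),\qquad b\in\mathcal B .$$
Their poles form the *dimension spectrum*.

**Previous results.** Connes [C] tested whether quantum groups fit this framework. For the Chakraborty–Pal triple on $SU_q(2)$ [CP], he proved that the poles are simple and lie at $1,2,3$, and he computed the local cocycle. Van Suijlekom, Dąbrowski, Landi, Sitarz and Várilly [S+] did the same for the isospectral Dirac operator on $SU_q(2)$. Similar results hold for quantum spheres [DD, PS]. These proofs use explicit Clebsch–Gordan coefficients.

Neshveyev and Tuset constructed an equivariant isospectral Dirac operator on every $G_q$ [NT1] and identified its K-homology class [NT2]. It is defined through a Drinfeld twist, for which no explicit formula is available. To my knowledge, its dimension spectrum was not known to be discrete for any simple group of rank at least two.

**New results.** Let $G$ have dimension $d$ and rank $r$, and let $(\mathbb C[G_q],\mathcal H,D)$ be the Neshveyev–Tuset triple. Let $\mathcal A\subset C(G_q)$ be the smallest algebra containing $\mathbb C[G_q]$ whose matrix algebras are stable under holomorphic functional calculus. It has the same K-theory as $C(G_q)$.

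**Theorem A.** *The triple $(\mathcal A,\mathcal H,D)$ is regular. Every $\zeta_b$ extends meromorphically to $\mathbb C$, with polynomial growth at infinity in vertical strips. Its poles lie in $\{d,d-1,d-2,\dots\}$ and have order at most $r$.*

**Theorem B.** *For every $G$ and every $0<q<1$, some $\zeta_b$ has a pole of order $r$.*

For $q=1$ all poles are simple, although $D$ has the same spectrum. In higher rank, $G_q$ therefore resembles a singular space; compare the double poles of conical manifolds [Le].

**Corollary.** *The Chern character of $(\mathcal A,\mathcal H,D)$ is represented by the residue cocycle with components, for $n\equiv d \pmod 2$,*
$$\varphi_n(a_0,\dots,a_n)=\sum_{|k|\le d-n}\frac{(-1)^{|k|}}{k!\prod_{j=1}^n(k_1+\dots+k_j+j)}\operatorname*{Res}_{s=0}\Gamma\big(s+|k|+\tfrac n2\big)\operatorname{Tr}\Big(\varepsilon a_0\prod_{j=1}^n[D,a_j]^{(k_j)}\,|D|^{-n-2|k|-2s}\Big).$$
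*This cocycle computes the index map $K_d(C(G_q))\to\mathbb Z$, which is surjective.*

Here $T^{(k)}$ is the $k$-fold commutator with $D^2$. The factor $\varepsilon$ is the grading for even $d$ and $\sqrt{2\mathrm i}$ for odd $d$, with the conventions of [CM]. The corollary is the theorem of [CM], which applies by Theorem A. Surjectivity holds because $[D]$ corresponds to the classical Dirac class under a KK-equivalence [NT2]. I do not evaluate the individual residues in closed form, as Connes did in rank one.

**Method.** We show that traces over Peter–Weyl blocks are symbols in the highest weight, uniformly up to the walls of the Weyl chamber. A Koszul-type symmetry (§4) replaces explicit Clebsch–Gordan coefficients. A uniform estimate for the Knizhnik–Zamolodchikov equation (§5) controls the twist. The first-order term of that estimate is the Casimir connection [FMTV, TL], whose poles on the walls produce Theorem B.

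## 2. Conventions and regularity

Short roots have square length $2$, and $\mathfrak h$ is identified with $\mathfrak h^*$. Identify the dominant weights $P_+$ with $\mathbb N^r$ by $\lambda=\sum\lambda_i\omega_i$. Put
$$c_\lambda=(\lambda,\lambda+2\rho),\qquad z_i=q^{(\lambda,\alpha_i)},\qquad \hbar=\frac{\log q}{\pi \mathrm i},\qquad \langle x\rangle=1+|x|.$$
Modules are finite-dimensional and unitary, $V[\nu]$ is a weight space, and $V_\lambda=0$ for $\lambda\notin P_+$.

Choose root vectors $E_\alpha$ and $F_\alpha=E_\alpha^*$ in $\mathfrak g$ with $(E_\alpha,F_\alpha)=1$. Let $t\in\mathfrak g\otimes\mathfrak g$ be the Casimir tensor. Then
$$2\sum_{\alpha>0}F_\alpha E_\alpha=c_\lambda-c_\mu\quad\text{on }V_\lambda[\mu].\tag{1}$$

For $U_q\mathfrak g$ we use generators $e_i$, $f_i=e_i^*$, $k_i$, where $k_i=q^{(\mu,\alpha_i)}$ in weight $\mu$, and
$$e_if_j-q^{-(\alpha_i,\alpha_j)}f_je_i=\delta_{ij}(1-k_i^2),\qquad \Delta e_i=e_i\otimes1+k_i\otimes e_i .\tag{2}$$
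In the notation of [NT1], $k_i=K_{\bar\imath}^{-2}$ and $e_i$ is a multiple of $K_{\bar\imath}^{-1}Y_{\bar\imath}$, where $\alpha_{\bar\imath}=-w_0\alpha_i$.

The quantum Casimir operator [Lu, §6.1] is a sum $\Omega=1+\sum c_{IJ}f_Ie_J$ over nonempty words $I,J$ of equal weight, with constant coefficients. It satisfies
$$\Omega=q^{c_\lambda-c_\mu}\quad\text{on }V_\lambda[\mu].\tag{3}$$

We recall the construction of [NT1]. The simple modules of $G$ and $G_q$ are realised on the same Hilbert spaces $V_\lambda$. Their unit highest weight vectors are $\xi^0_\lambda$ and $\xi_\lambda$. A natural unitary $\mathcal F$ intertwines the classical and quantum tensor products. The R-matrix is $\mathcal F_{21}q^t\mathcal F^*$, and
$$(\iota\otimes\Delta^0)(\mathcal F^*)(1\otimes\mathcal F^*)(\mathcal F\otimes1)(\Delta^0\otimes\iota)(\mathcal F)=\Phi .$$
Here $\Delta^0$ is the classical coproduct and $G_0=G_1\Phi$, where $G_0,G_1$ solve
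$$G'(x)=\hbar\Big(\frac{t_{12}}x+\frac{t_{23}}{x-1}\Big)G(x),\qquad 0<x<1 .$$
They are normalised so that $G_0(x)x^{-\hbar t_{12}}$ and $G_1(1-x)x^{-\hbar t_{23}}$ are holomorphic at $0$ with value $1$. In particular, $\Phi$ fixes joint eigenvectors of $t_{12}$ and $t_{23}$.

Let $S$ be the spinor module, with Clifford multiplication $\gamma$. It is a multiple of $V_\rho$. Then
$$\mathcal H=\bigoplus_\lambda\overline{V_\lambda}\otimes V_\lambda\otimes S,\qquad D=1\otimes\mathcal F\big(-(\iota\otimes\gamma)(t)+1\otimes c\big)\mathcal F^*,$$
where $c$ is a certain invariant element of the Clifford algebra. The commutators $[D,a]$, $a\in\mathbb C[G_q]$, are bounded. On the $V_{\lambda+\sigma}$-isotypic part of $V_\lambda\otimes S$, the operator $D^2$ is the scalar
$$Q_\sigma(\lambda)=\tfrac12|\lambda+\rho|^2+\tfrac12|\lambda+\sigma+\rho|^2-\tfrac14|\rho|^2>0 .$$

Let $\phi_a:V_{\lambda+\nu_a}\to V\otimes V_\lambda$ be intertwiners with $\sum\phi_a\phi_a^*=1$, and put $x_{a,v}=\phi_a^*(v\otimes\cdot\,)$ for $v\in V$. By the orthogonality relations [NT2, §3], the matrix coefficients of $V$ act on $\overline{V_\lambda}\otimes V_\lambda$ as the operators
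$$\sum_a\Big(\frac{\dim_qV_\lambda}{\dim_qV_{\lambda+\nu_a}}\Big)^{1/2}\ \overline{x_{a,v'}}\otimes x_{a,v},\qquad v,v'\in V.\tag{4}$$

**Regularity** follows easily. For $a\in\mathbb C[G_q]$, both $a$ and $[D,a]$ are finite sums of bounded operators that shift $(\lambda,\sigma)$ by fixed amounts. On each summand, $\delta$ is multiplication by a bounded function $Q_{\sigma'}(\lambda+\nu)^{1/2}-Q_\sigma(\lambda)^{1/2}$. Regularity passes to the holomorphic closure [R].

## 3. Symbols and their zeta functions

For $p\in\mathbb R^m$ write $p_j=\tan\vartheta_j$. Call a smooth function $F(p)$ *tame* if it and all its $\vartheta$-derivatives are bounded. A *symbol* on $\mathbb N^k$ is a function $F(\ell(n))$, with $F$ tame and $\ell:\mathbb Z^k\to\mathbb Z^m$ linear. Let $\mathcal S$ be the algebra generated by symbols and polynomials. We use the same terms for matrix functions.

Symbols are stable under translations (extending by zero) and under smooth functional calculus of self-adjoint matrices. A bounded inverse of a symbol is a symbol. For an integral linear form $\ell$, the function $\phi(\ell(n))$ is a symbol if the sequence $\phi$ converges rapidly at $\pm\infty$, or if $\phi(j)=1/(j+c)$ for large $|j|$.

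Given an ordering of the coordinates $\lambda_i$, rename them $n_1>\dots>n_r$ and put $x_j=n_{j+1}/n_j$. For a function homogeneous of degree zero, $\mathrm{CT}$ denotes the constant term of its Laurent series in $x_1,\dots,x_{r-1}$.

**Lemma 1.** *Let $f\in\mathcal S$. Let $Q(\lambda)$ be $|\lambda|^2$ plus a real affine function, positive on $\mathbb N^r$. Put $Z(s)=\sum_\lambda f(\lambda)Q(\lambda)^{-s/2}$.*

*(a) $Z$ is meromorphic, with integer poles of order at most $r$ and polynomial growth in vertical strips.*

*(b) Suppose that $j^{-k}f(j\lambda)\to g(\lambda)$ as $j\to\infty$, for $\lambda$ off finitely many hyperplanes. Suppose $g$ is rational with denominator a product of roots. Then the coefficient of $(s-k-r)^{-r}$ in $Z$ is*
$$\sum_{\text{orderings}}\mathrm{CT}\big(\lambda_1\cdots\lambda_r\,g(\lambda)\,|\lambda|^{-k-r}\big).$$

*Proof.* (a) We use Hepp's sector decomposition. Subdivide the orthant into unimodular simplicial cones on which no linear form occurring in $f$ changes sign. In each cone, sort the coordinates by size, merging equal ones. This partitions $\mathbb N^r\setminus0$ into finitely many sets
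$$\{n_1v_1+\dots+n_lv_l:\ n_1>\dots>n_l\ge1\},\qquad l\le r,$$
where the $v_j$ are independent and lie in one cone.

Put $x_j=n_{j+1}/n_j$, with $n_{l+1}=1$. Each of our linear forms is zero or equals $\pm n_j(c+c'x_j+c''x_jx_{j+1}+\cdots)$, with $c>0$ and the other coefficients nonnegative. Since $1/n_j=x_j\cdots x_l$, its arctangent is smooth on $[0,1]^l$. Also $Q/n_1^2$ is a polynomial in $x$, positive where $1/n_1$ is small.

Up to finitely many terms, the sum over one set is therefore $Z_l(F_s;s-K)$, where
$$Z_l(F;s)=\sum_{n_1>\dots>n_l\ge1}\frac{n_1^{-s}}{n_1\cdots n_l}F(x).$$
Here $K$ is a large integer, and $F_s\in C^\infty([0,1]^l)$ is entire in $s$ with polynomial growth in vertical strips.

The series $Z_l$ converges for $\operatorname{Re}s>0$. The sum over $n_1$ is $n_2^{-s}$ times a Riemann sum of $u^{-s-1}F(1/u,x_2,\dots,x_l)$ on $[1,\infty)$, with mesh $1/n_2=x_2\cdots x_l$. The Euler–Maclaurin formula of order $m$ gives
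$$Z_l(F;s)=Z_{l-1}\Big(\int_0^1x_1^{s-1}F(x_1,\cdot)\,dx_1+F_{s,m}\,;\ s\Big)+R_m(s),$$
with $Z_0(F;s)=F$. The boundary term $F_{s,m}$ is smooth in $x_2,\dots,x_l$ and polynomial in $s$. The remainder in the Riemann sum is $O(n_2^{-m})$, so $R_m$ is holomorphic for $\operatorname{Re}s>-m$.

The integral has simple poles at $s=-a$, $a\in\mathbb N$, with residue the Taylor coefficient of $x_1^a$. All bounds are polynomial in $s$ on vertical strips and involve finitely many derivatives of $F$. Induction on $l$ proves (a). It also shows that the coefficient of $(s+a)^{-l}$ in $Z_l(F;s)$ is the Taylor coefficient of $(x_1\cdots x_l)^a$ in $F$.

(b) Only sets with $l=r$ contribute. For $s=k+r$ and $a=K-s$,
$$F_s=(x_1\cdots x_r)^a\,n_1\cdots n_r\,f\,Q^{-s/2}.$$
Along a ray, $x_1,\dots,x_{r-1}$ are fixed and $x_r\to0$. So $g$ determines the coefficient of $x_r^a$ on a dense set of $(x_1,\dots,x_{r-1})$, hence everywhere. We may therefore replace $Z$ by $\sum_{\lambda_i\ge1}g(\lambda)|\lambda|^{-s}$. For this sum the orthant needs no subdivision, and the formula follows. ∎

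## 4. Quantum recoupling and a Koszul symmetry

Fix a $G_q$-module $Y$. Call $z_i,\ z_ik_i,\ z_ie_i,\ z_if_i$ the *basic* functions $P_+\to\operatorname{End}Y$. A function is *standard* if it is obtained from these and scalar constants by finitely many of the following operations:

- sums, products and adjoints;
- taking entries of $g(A+A^*)$, where $g\in C_c^\infty(\mathbb R)$ and $A$ is a matrix of functions already obtained.

Fourier inversion for $g$ shows that, for standard $W$ and any $y\in\operatorname{End}Y$,
$$\|[y,W(\lambda)]\|\le C_W\max_{B\text{ basic}}\|[y,B(\lambda)]\|.\tag{5}$$
A formula for $W$ restricts to submodules of $Y$. So (5) also holds when different values of $\lambda$ are used on different summands of $Y$.

Let $\mathsf P$ denote the orthogonal projection of a module onto its highest weight vectors. Compress $\mathsf P$ on $V_\lambda\otimes Y$ to $\xi_\lambda\otimes Y$ to get $\Gamma_\lambda\in\operatorname{End}Y$. Compress $\mathsf P$ on $V\otimes V_\lambda$ to $V\otimes\xi_\lambda$ to get $\Gamma'_\lambda\in\operatorname{End}V$. Their inverses are taken on their supports.

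Let $(v_a)$ be an orthonormal basis of $V$, with weights $\nu_a$, and let $y\in Y[\sigma]$. Define intertwiners by
$$\phi_a(\lambda)\,\xi_{\lambda+\nu_a}=\mathsf P\big(\Gamma_\lambda'^{-1/2}v_a\otimes\xi_\lambda\big),\qquad \psi_\lambda(y)\,\xi_{\lambda+\sigma}=\mathsf P\big(\xi_\lambda\otimes\Gamma_\lambda^{-1/2}y\big).$$
Let $J_\lambda:V_\lambda\otimes Y\to\bigoplus_\sigma V_{\lambda+\sigma}\otimes Y[\sigma]$ be the adjoint of $x\otimes y\mapsto\psi_\lambda(y)x$. From now on, $x_{a,v}$ refers to these $\phi_a$.

**Lemma 2.** *We have $\sum\phi_a\phi_a^*=1$, and $J_\lambda$ is an isometry. The functions $\Gamma_\lambda^{\pm1/2}$ are standard, and hence so is the projection $\pi(\lambda)$ defined by $J_\lambda J_\lambda^*=1\otimes\pi(\lambda)$. There are standard functions $W_{ab}$ with*
$$J_{\lambda+\nu_a}(x_{a,v}\otimes1)J_\lambda^*=\sum_bx_{b,v}\otimes W_{ab}(\lambda).\tag{6}$$

*Proof.* *A spectral gap.* By (2), $\|f_ix\|^2\le q^{-(\alpha_i,\alpha_i)}\|e_ix\|^2+\|x\|^2$. By induction on the height of $\beta$, the $e_i$ and $f_i$ are bounded on $V_\lambda[\lambda-\beta]$ uniformly in $\lambda$. For $x$ in that space and $\beta\ne0$, (3) gives
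$$(1-q)\|x\|\le\|(1-\Omega)x\|\le C_\beta\max_i\|e_ix\| .$$

Let $w$ be a highest weight vector in $V_\lambda\otimes Y$ or $V\otimes V_\lambda$. Let $w_\beta$ be its component of weight $\lambda-\beta$ in the factor $V_\lambda$. Only finitely many $\beta$ occur, independently of $\lambda$. The equations $e_iw=0$ give $\|w_\beta\|\le C\max_i\|w_{\beta-\alpha_i}\|$ for $\beta\neq0$, so $\|w\|\le C\|w_0\|$.

Thus the nonzero spectra of $\Gamma_\lambda$ and $\Gamma'_\lambda$ are uniformly bounded below. Also $\mathsf P(\xi_\lambda\otimes Y)$ and $\mathsf P(V\otimes\xi_\lambda)$ contain all highest weight vectors. The first sentence of the lemma follows.

*The projector.* In a nondominant weight, $\mathsf P=0$. In a dominant weight $\mu$, (3) gives
$$\mathsf P=\prod_\beta\frac{\Omega-q^{c_{\mu+\beta}-c_\mu}}{1-q^{c_{\mu+\beta}-c_\mu}} .$$
Here $\beta$ runs over any finite set of nonzero sums of positive roots containing all those for which $\mu+\beta$ is a weight of the module. Each $q^{c_{\mu+\beta}-c_\mu}$ is at most $q$, and is a constant times a monomial in the $k_i$. Dominance means that all $k_i\le1$; otherwise some $k_i\ge q^{-1}$. So, at bounded distance from the top weight, $\mathsf P$ is a fixed polynomial in the $e_i$, the $f_i$ and smooth functions of monomials in the $k_i$.

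On a vector $f_I\xi_\lambda$, the operator $k_i$ is a constant times $z_i$. By (2), $e_if_I\xi_\lambda$ is a combination of such vectors with coefficients polynomial in $z$. By the coproduct formula, every generator acting on $Y$ is accompanied by $k_i$ acting on $V_\lambda$, and so by a factor $z_i$.

Consequently, on $V\otimes V_\lambda\otimes Y$, the compression of any product of $\mathsf P_{12},\mathsf P_{23},\mathsf P_{123}$ to $V\otimes\xi_\lambda\otimes Y$ has standard entries. In particular $\Gamma_\lambda$ is standard, and the entries of $\Gamma'_\lambda$ are standard functions of the $z_i$ alone. The spectral gap gives the same for their powers $\pm\frac12$.

*Recoupling.* Let $y\in Y[\sigma]$. Inserting $\sum_b\phi_b\phi_b^*=1$ on $V\otimes V_{\lambda+\sigma}$ gives (6), where $\langle W_{ab}y,y'\rangle$ is the scalar
$$\psi_{\lambda+\nu_a}(y')^*\,(\phi_a(\lambda)^*\otimes1)\,(1\otimes\psi_\lambda(y))\,\phi_b(\lambda+\sigma).$$
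Evaluated on highest weight vectors, it equals
$$\Big\langle\mathsf P_{12}\mathsf P_{123}\mathsf P_{23}\big(\Gamma_{\lambda+\sigma}'^{-1/2}v_b\otimes\xi_\lambda\otimes\Gamma_\lambda^{-1/2}y\big),\ \Gamma_\lambda'^{-1/2}v_a\otimes\xi_\lambda\otimes\Gamma_{\lambda+\nu_a}^{-1/2}y'\Big\rangle .$$
The projectors make this zero when a required weight is nondominant. Replacing $\lambda$ by $\lambda+\sigma$ replaces $z_i$ by $z_ik_i$, and replacing it by $\lambda+\nu_a$ rescales $z_i$. So $W_{ab}$ is standard. ∎

Fix $i$ and let $M=\dim V_{\omega_i}$. For $0\le j\le M$, let $Y_j$ be the $G_q$-module with the character of $\Lambda^jV_{\omega_i}$. Put
$$V_\lambda^\sharp=\bigoplus_jV_{\lambda-j\omega_i}\otimes Y_j ,$$
graded by the parity of $j$. For a family $x(\lambda):V_\lambda\to V_{\lambda+\nu}$, put $x^\sharp(\lambda)=\bigoplus_jx(\lambda-j\omega_i)\otimes1$.

**Lemma 3.** *There are odd self-adjoint contractions $U_\lambda$ on $V_\lambda^\sharp$ such that, for every $V$, $a$ and $v$,*
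$$U_\lambda^2=1+O(z_i),\qquad U_{\lambda+\nu_a}x_{a,v}^\sharp-x^\sharp_{a,v}U_\lambda=O(z_i),$$
*uniformly on $P_+$.*

*Proof.* We may assume that $\lambda_i$ is large. Give $Y=\bigoplus Y_j$ shifted weights, by subtracting $j\omega_i$ on $Y_j$. Write $Y\{\tau\}$ for the shifted weight spaces. With these weights, $Y$ is still a module over the Levi subalgebra generated by the torus and the $e_l,f_l$, $l\ne i$. Its even and odd parts have the same character, because
$$\sum_j(-1)^je^{-j\omega_i}\operatorname{ch}Y_j=\prod_{\nu\text{ weight of }V_{\omega_i}}(1-e^{\nu-\omega_i})=0 .$$
Hence there is an odd self-adjoint unitary $\upsilon$ on $Y$ that preserves shifted weights and commutes with $e_l,f_l,k_l$ for $l\ne i$.

The maps $J_{\lambda-j\omega_i}$ form an isometry $J^\sharp:V_\lambda^\sharp\to\bigoplus_\tau V_{\lambda+\tau}\otimes Y\{\tau\}$. Put $U_\lambda=J^{\sharp*}(1\otimes\upsilon)J^\sharp$.

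Evaluate the basic functions at $\lambda-j\omega_i$ on $Y_j$. Those of index $l\neq i$ commute with $\upsilon$, and those of index $i$ are $O(z_i)$. By (5) and Lemma 2, $1\otimes\upsilon$ commutes up to $O(z_i)$ with $J^\sharp J^{\sharp*}$ and with $J^\sharp x_{a,v}^\sharp J^{\sharp*}$. Both estimates follow. ∎

## 5. The twist at large highest weight

Put $\chi(y)=e^y/(1+e^y)$, so that $\chi'=\chi(1-\chi)$. Define the norms $\|f\|_k=\max_{j\le k}\sup_y e^{-y/2}|f^{(j)}(y)|$. Regard $p\in\mathbb R^m$ as a diagonal matrix.

**Lemma 4.** *Suppose that each of the $m\times m$ matrices $N$ and $N+C$ is upper or lower triangular, with imaginary diagonal. Then*
$$\kappa'=(\mathrm ip+N+\chi C)\kappa+\chi C$$
*has a unique solution $\kappa(y,p)$ that is $O(e^{y/2})$ as $y\to-\infty$. This solution and all its $\vartheta$-derivatives are bounded in every norm $\|\cdot\|_k$, uniformly in $p$.*

*Proof.* Put $R=N+\chi C$ and $\mathsf L=\partial_y-\mathrm ip-R$. Conjugation by a fixed positive diagonal matrix makes the off-diagonal part of $N$ have norm at most $1/4$, without changing $p$. The diagonal part of $\mathrm ip+N$ is skew-adjoint, and $\chi$ is integrable on $(-\infty,0]$. Gronwall's inequality bounds the propagator from $y'$ to $y\ge y'$ by $C_0e^{(y-y')/4}$ on this half-line, uniformly in $p$. The same argument with $N+C$ applies on $[0,\infty)$.

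This proves uniqueness. It also shows that $\mathsf L^{-1}$, defined by integration from $-\infty$, is uniformly bounded for $\|\cdot\|_0$. We have
$$(\mathsf L^{-1}f)'=\mathsf L^{-1}(f'+R'\mathsf L^{-1}f),\qquad \mathsf L^{-1}(\mathrm ipf)=-f+\mathsf L^{-1}(f'-Rf).$$
By the first identity, $\mathsf L^{-1}$ is uniformly bounded for each $\|\cdot\|_k$. It is smooth in $p$ by the resolvent identity. By the second identity and $\sec\vartheta=\cos\vartheta+p\sin\vartheta$,
$$\|\mathsf L^{-1}\sec\vartheta\, f\|_k\le C_k\|f\|_{k+1}.$$

Now $\mathsf L^{-1}\sec\vartheta$ is the inverse of $\tilde{\mathsf L}=\cos\vartheta\,(\partial_y-R)-\mathrm i\sin\vartheta$, whose coefficients have bounded derivatives. Differentiate $\tilde{\mathsf L}\kappa=\cos\vartheta\,\chi C$ with respect to $\vartheta$, and use induction on the order of the derivative. ∎

From now on $Y=S$. Let
$$H_\lambda=\bigoplus_\sigma\operatorname{Hom}_{G_q}(V_{\lambda+\sigma},V_\lambda\otimes S).$$
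For an intertwiner $\psi$ into a tensor product of two modules, let $\psi^0=\mathcal F^*\psi$ be the corresponding classical intertwiner. Define the quantum and classical *leading terms* $H_\lambda\to S$ by
$$L_\lambda\psi=(\langle\xi_\lambda|\otimes1)\,\psi\,\xi_{\lambda+\sigma},\qquad L^0_\lambda\psi=(\langle\xi^0_\lambda|\otimes1)\,\psi^0\xi^0_{\lambda+\sigma}.$$
Thus $\Gamma_\lambda=L_\lambda L_\lambda^*$ and $J_\lambda=1\otimes\Gamma_\lambda^{-1/2}L_\lambda$.

By [PRV], $L_\lambda^0$ is injective with range $\bigcap_i\ker E_{\alpha_i}^{\lambda_i+1}$. So both leading term maps are bijective when all $\lambda_i$ are large. For such $\lambda$ put
$$I(\lambda)=L_\lambda(L^0_\lambda)^{-1},\qquad K_\nu(\lambda)=I(\lambda+\nu)^{-1}I(\lambda).$$

**Proposition 5.** *There are unitaries $u(\lambda)$ on $S$, $\lambda\in P_+$, carrying classical weight spaces to quantum ones, such that:*

*(a) $u(\lambda+\nu)^*W(\lambda)u(\lambda)$ is a symbol for every standard $W$ and every weight $\nu$;*

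*(b) $J_\lambda DJ_\lambda^*=1\otimes u(\lambda)\mathsf d(\lambda)u(\lambda)^*$ with $\mathsf d\in\mathcal S$.*

*Moreover, on closed subcones of the open chamber,*
$$K_\nu=1+\hbar\mathsf A_\nu+O(|\lambda|^{-2}),\qquad \mathsf A_\nu=\sum_{\alpha>0}\frac{(\nu,\alpha)}{(\lambda,\alpha)}F_\alpha E_\alpha .\tag{7}$$

*Proof.* **Step 1: classical leading terms.** Let $w=\sum w_\beta$ be a classical highest weight vector in $V_\lambda\otimes S$. Then $(E_\alpha\otimes1)w_\beta=-(1\otimes E_\alpha)w_{\beta-\alpha}$. For $Z\in\operatorname{End}S$ and $\beta\neq0$, (1) gives
$$\langle(1\otimes Z)w_\beta,w_\beta\rangle=\frac2{c_\lambda-c_{\lambda-\beta}}\sum_\alpha\langle(1\otimes F_\alpha ZE_\alpha)w_{\beta-\alpha},w_{\beta-\alpha}\rangle .$$
If the denominator is not positive, then $w_\beta=0$ and we read the coefficient as $0$.

Iteration gives $\|w\|^2=\langle\mathsf N(\lambda)w_0,w_0\rangle$ for a symbol $\mathsf N\ge1$. The projection onto the range of $L^0_\lambda$ is also a symbol. Hence so is $\Gamma^0_\lambda=L_\lambda^0L_\lambda^{0*}$, which is the inverse of the compression of $\mathsf N$ to that range. Together with the spectral gap in Lemma 2, the bounds on $\mathsf N$ show that $I$ and $I^{-1}$ are bounded.

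The same relation for $w_\beta$ gives
$$L^0_\lambda D=(-\gamma(\lambda)+c')L^0_\lambda,\tag{8}$$
with $c'\in\operatorname{End}S$ independent of $\lambda$.

**Step 2: three recoupling operators.** We use the intertwiners from the Kazhdan–Lusztig construction of the fibre functor, as presented in [NT3].

Let $T^0_{\eta,\lambda}$ send $\xi^0_{\eta+\lambda}$ to $\xi^0_\eta\otimes\xi^0_\lambda$. Then $T_{\eta,\lambda}=\mathcal FT^0_{\eta,\lambda}$ sends $\xi_{\eta+\lambda}$ to $\xi_\eta\otimes\xi_\lambda$ times a phase. These phases form a 2-cocycle on $P_+$, since $\Phi$ fixes products of highest weight vectors. The cocycle is symmetric, since $q^t$ and the R-matrix act on the respective products of highest weight vectors by $q^{(\eta,\lambda)}$. A commutative extension of $\mathbb N^r$ by the circle splits. So we may rephase the $\xi_\lambda$ to make all these phases equal to $1$.

For $\lambda_i\ge1$, define $\tau^0_\lambda:V_{\lambda+\omega_i-\alpha_i}\to V_{\omega_i}\otimes V_\lambda$ by the highest weight vector
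$$F_{\alpha_i}\xi^0_{\omega_i}\otimes\xi^0_\lambda-\lambda_i^{-1}\,\xi^0_{\omega_i}\otimes F_{\alpha_i}\xi^0_\lambda .$$
Then $\tau_\lambda=\mathcal F\tau_\lambda^0$ sends the quantum highest weight vector to
$$A\,\xi_{\omega_i}\otimes f_i\xi_\lambda+A'f_i\xi_{\omega_i}\otimes\xi_\lambda .$$
This vector is killed by $e_i$, and its norm is bounded above and below. By (2), $|A|$ is bounded above and below.

*The coefficient $A$ depends only on $\lambda_i$.* Indeed, for $j\ne i$ we have $(\tau^0_\lambda\otimes1)T^0=(1\otimes T^0)\tau^0_{\lambda+\omega_j}$ as maps into $V_{\omega_i}\otimes V_\lambda\otimes V_{\omega_j}$. The image consists of joint eigenvectors of $t_{12}$ and $t_{23}$, so $\Phi$ fixes it. The same identity therefore holds for $\tau$ and $T$, and it gives $A(\lambda+\omega_j)=A(\lambda)$.

Put $\mu=\lambda+\sigma$. For intertwiners $\phi:V_{\lambda+\nu}\to V_\eta\otimes V_\lambda$, $\phi':V_{\mu+\nu'}\to V_\eta\otimes V_\mu$ and $\psi:V_\mu\to V_\lambda\otimes S$, define
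$$\Theta\psi=(\phi^*\otimes1)(1\otimes\psi)\phi',\qquad\text{so that}\quad(\Theta\psi)^0=(\phi^{0*}\otimes1)\Phi^{-1}(1\otimes\psi^0)\phi'^0 .$$
We need three choices of $(\phi,\phi')$, with $\eta=\omega_i$ in the last two. The coproduct formula gives
$$L_{\lambda+\nu}\Theta=\begin{cases}L_\lambda&\text{for }(T,T),\\ A(\mu_i)\,z_if_i\,L_\lambda&\text{for }(T,\tau),\\ -\overline{A(\lambda_i)}\,z_ie_i\,L_\lambda&\text{for }(\tau,T).\end{cases}\tag{9}$$

**Step 3: the same operators in classical leading terms.** For a classical highest weight vector $w'\in V_\eta\otimes V_\lambda\otimes S$, let $\operatorname{lt}w'\in V_\eta\otimes S$ be its contraction with $\xi_\lambda^0$. By (1) and $E_\alpha w'=0$, the operators $t_{12}$ and $t_{23}$ act on these contractions as $\mathsf a-\mathsf r_-$ and $\mathsf b-\mathsf r_+$. Here
$$\mathsf r_-=\sum_\alpha F_\alpha\otimes E_\alpha,\qquad\mathsf r_+=\sum_\alpha E_\alpha\otimes F_\alpha .$$
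The operators $\mathsf a$ and $\mathsf b$ are diagonal, with values
$$\mathsf a_\nu=\tfrac12(c_{\lambda+\nu}-c_\lambda-c_\eta)\ \text{ on }V_\eta[\nu],\qquad \mathsf b_\sigma=\tfrac12(c_{\lambda+\sigma}-c_\lambda-c_\rho)\ \text{ on }S[\sigma].$$

Put $s=L^0_\lambda\psi$, $w=(1\otimes\psi^0)\phi'^0\xi^0_{\mu+\nu'}$ and $v=\operatorname{lt}w$. For $\phi'=T$ and $\phi'=\tau$ respectively,
$$v=\xi_\eta^0\otimes s,\qquad v=F_{\alpha_i}\xi^0_\eta\otimes s-\mu_i^{-1}\xi^0_\eta\otimes F_{\alpha_i}s .$$
Also $L^0_{\lambda+\nu}\Theta\psi=\mathsf l\operatorname{lt}(\Phi^{-1}w)$, where for $\phi=T$ and $\phi=\tau$ respectively,
$$\mathsf l=\langle\xi_\eta^0|,\qquad\mathsf l=\langle F_{\alpha_i}\xi_\eta^0|+\lambda_i^{-1}\langle\xi_\eta^0|(E_{\alpha_i}\otimes1+1\otimes E_{\alpha_i}).$$
The maps $s\mapsto v$ and $\mathsf l$ are symbols. We have $t_{23}w=\mathsf b_\sigma w$. We also have $\mathsf l(\mathsf a-\mathsf r_-)=\mathsf a_\nu\mathsf l$ on contractions of highest weight vectors.

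Substitute $x=1-\chi(y)$, and write $\operatorname{lt}(G_1(x)w)=x^{\hbar\mathsf a_{\nu'}}(1-x)^{\hbar\mathsf b_\sigma}h(y)$. Then $h=v+O(e^y)$ as $y\to-\infty$, and
$$h'=\hbar\big[(1-\chi)(\mathsf b-\mathsf b_\sigma-\mathsf r_+)-\chi(\mathsf a-\mathsf a_{\nu'}-\mathsf r_-)\big]h .\tag{10}$$
On $(V_\eta\otimes S)[\nu'+\sigma]$ this has the form $h'=(\mathrm ip+N+\chi C)h$, with
$$\mathrm ip=\hbar(\mathsf b-\mathsf b_\sigma),\qquad N=-\hbar\mathsf r_+,\qquad N+C=\hbar\big(\mathsf r_--(\mathsf a+\mathsf b-\mathsf a_{\nu'}-\mathsf b_\sigma)\big).$$
The matrices $N$ and $C$ do not depend on $\lambda$. They satisfy the hypothesis of Lemma 4 when a basis is ordered by the height of the $V_\eta$-weight. Hence $h=(1+\kappa)v$.

Put $\mathrm i\theta=\hbar(\mathsf a_{\nu'}-\mathsf a_\nu)$. Since $G_1w=G_0\Phi^{-1}w$, the vector $\mathsf l\operatorname{lt}(\Phi^{-1}w)$ is the limit of $e^{-\mathrm i\theta y}\mathsf lh(y)$ as $y\to+\infty$. By (10),
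$$(e^{-\mathrm i\theta y}\chi\,\mathsf lh)'=e^{-\mathrm i\theta y}\chi'\,\mathsf l(1-C)h .$$
Therefore
$$L^0_{\lambda+\nu}\Theta\psi=\mathsf l\Big(\int_{\mathbb R}e^{-\mathrm i\theta y}\chi'(y)(1-C)(1+\kappa(y,p))\,dy\Big)v .\tag{11}$$

By Lemma 4, the integral is Schwartz in $\theta$ and tame in $p$. Each entry of $p$ is a real affine function of an integral linear form in $\lambda$. So (11) is a symbol applied to $s$.

In the case $(T,T)$ we have $\theta=0$. In the other two cases, $\theta$ is a nonconstant affine function of $\lambda_i$. In those cases, rapid decay in $\theta$ shows that (11) remains a symbol after multiplication by any bounded function of $\lambda_i$.

**Step 4: construction of $u$.** Compare (9) and (11) on a translate $\lambda^\circ+P_+$ deep in the chamber.

The first case shows that $K_\eta$ is a symbol for dominant $\eta$. Its inverse is bounded, so every $K_\nu$ is a symbol. The other two cases, after division by $A$ or $\overline A$, show that $I^{-1}z_if_iI$ and $I^{-1}z_ie_iI$ are symbols.

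By the proof of Lemma 2, $\Gamma$ is a polynomial in the $z_ie_i$ and $z_if_i$, with coefficients that are scalar symbols on each weight space. So $I^{-1}\Gamma I=\Gamma^0I^*I$ is a symbol, and hence so is $I^*I$.

Let $u(\lambda)$ be the unitary in the polar decomposition of $I(\lambda+\lambda^\circ)$. Then $u(\lambda+\nu)^*u(\lambda)$ is a symbol, and so is $u^*Bu$ for every basic function $B$. Functional calculus proves (a).

For every $\lambda\in P_+$, including the walls, the case $(T,T)$ with $\eta=\lambda^\circ$ gives $L_\lambda=u(\lambda)Z(\lambda)L^0_\lambda$ for a symbol $Z$. By (8),
$$L_\lambda DL_\lambda^*=uZ(-\gamma(\lambda)+c')\Gamma^0Z^*u^* .$$
Multiplying on both sides by the standard function $\Gamma^{-1/2}$ proves (b).

**Step 5: the first-order term.** Take the case $(T,T)$ and put $k=h-v$. Let $k_\beta$ be its component in $V_\eta[\eta-\beta]\otimes S[\sigma+\beta]$. Since $\mathsf r_+v=0$, equation (10) reads
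$$\hbar^{-1}k_\beta'=\big((\lambda,\beta)+m_\beta\big)k_\beta-(1-\chi)(\mathsf r_+k)_\beta+\chi\,(\mathsf r_-(v+k))_\beta .$$
Here $m_\beta$ is affine in $\chi$ and independent of $\lambda$, and $m_0=0$.

The following estimates hold in all the norms of Lemma 4, on a closed subcone of the open chamber. We know $k=O(1)$, so the equation gives $k_\beta=O(|\lambda|^{-1})$ for $\beta\ne0$. Integrating the equation for $\beta=0$ gives $k_0=O(|\lambda|^{-1})$. Substituting these back gives
$$k_\beta=-\chi\,(\mathsf r_-v)_\beta/(\lambda,\beta)+O(|\lambda|^{-2}),\qquad\beta\ne0 .$$
Integrate the equation for $k_0$ once more, using $\int\chi(1-\chi)=1$. This proves (7) for dominant $\nu$. The identity $K_{\nu+\nu'}(\lambda)=K_{\nu'}(\lambda+\nu)K_\nu(\lambda)$ gives the general case. ∎

## 6. Proof of Theorem A

For $n=(\lambda,\mu)\in\mathbb N^{2r}$ put $\mathbb H_n=\overline{V_\lambda}\otimes V_\mu\otimes S$, and let $\mathbb H=\bigoplus\mathbb H_n$. Embed $\mathcal H$ in $\mathbb H$ by the maps $1\otimes(1\otimes u(\lambda)^*)J_\lambda$. Extend operators by zero.

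The scalar in (4) is a symbol, by Weyl's formula. So is the projection onto $S[\mu-\lambda]$. By (4), (6) and Proposition 5:

- every element of $\mathbb C[G_q]$ is a finite sum of operators $\overline{x_{a,v'}}\otimes x_{b,v}\otimes w(n)$, with $w$ a symbol;
- the projection $\Pi$ onto $\mathcal H$ is multiplication by a symbol;
- $D$ is multiplication by an element of $\mathcal S$.

Fix one linear map $\ell:\mathbb Z^{2r}\to\mathbb Z^m$ that serves for $\Pi$, for $D$, and for a finite generating set of $\mathbb C[G_q]$.

A *kernel* $X$ is a family of operators $X_\nu(n,p):\mathbb H_n\to\mathbb H_{n+\nu}$, $\nu\in\mathbb Z^{2r}$, smooth in $p\in\mathbb R^m$. Let $\pi_p(X)$ be the operator with blocks $X_\nu(n,p+\ell(n))$. Define products and adjoints of kernels so that every $\pi_p$ is a $*$-homomorphism. Explicitly,
$$(XX')_\nu(n,p)=\sum_{\nu'}X_{\nu-\nu'}(n+\nu',p+\ell(\nu'))\,X'_{\nu'}(n,p).$$

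For each of the $2r$ coordinates $n_i$, with unit vector $\epsilon_i$, put
$$X^\sharp_\nu(n,p)=\bigoplus_jX_\nu(n-j\epsilon_i,p)\otimes1_{Y_j}.$$
The map $X\mapsto X^\sharp$ is a $*$-homomorphism. Let $U$ be the operator of Lemma 3 on the corresponding tensor factor. On the factor $\overline{V_\lambda}$ we use the complex conjugates of $U$ and $Y_j$.

Let $\mathfrak A$ consist of the kernels for which, for all $k$, $i$ and all $\vartheta$-derivatives $\partial^a$,
$$\sup_{\nu,n,p}\langle\nu\rangle^k\|\partial^aX_\nu(n,p)\|<\infty,\qquad\sup_{\nu,n,p}\langle\nu\rangle^k\langle n_i\rangle^k\|\partial^a[U,X^\sharp]_\nu(n,p)\|<\infty .\tag{12}$$
Translating $p$ by $c$ increases bounds on derivatives of order $|a|$ by a factor $O(\langle c\rangle^{2|a|})$. Hence $\mathfrak A$ is a unital Fréchet $*$-algebra.

Put $\mathfrak B=\pi_0(\mathfrak A)$. The algebra $\mathfrak A$ contains every tame function $F(p)\in\operatorname{End}S$. By Lemma 3, it contains the kernels $\overline{x_{a,v'}}$ and $x_{b,v}$, which do not depend on $p$. So $\mathfrak B$ contains $\Pi$ and $\mathbb C[G_q]$.

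**Lemma 6.** *(a) The matrix algebras over $\mathfrak B$ are stable under holomorphic functional calculus.*

*(b) For $b\in\mathfrak B$, the trace of the diagonal block of $b$ on $\mathbb H_n$ belongs to $\mathcal S$, as a function of $n$.*

*Proof.* (a) We use the familiar method of polynomial bounds on exponentials; compare [BC]. Let $X=X^*\in\mathfrak A$, and define the kernel $e^{\mathrm itX}$ through the representations $\pi_p$. We claim that its seminorms (12) grow polynomially in $t$.

Fix $n^0$. Let $A(p)$ be the image of $X$, or of $X^\sharp$, under $\pi_{p-\ell(n^0)}$. The value of the exponential kernel at $(\nu,n^0,p)$ is the $(n^0+\nu,n^0)$ block of $e^{\mathrm itA(p)}$. All constants below are independent of $n^0$ and $p$.

Iterated commutators of $A$ with the coordinate operators $n_i$ are bounded. By Duhamel's formula, the $(n',n)$ block of $e^{\mathrm itA}$ is therefore $O(\langle t\rangle^k\langle n'-n\rangle^{-k})$ for every $k$. By (12), the blocks of $\partial^aA$ and $\partial^a[U,A]$ are respectively
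$$O\big(\langle n'-n\rangle^{-k}\langle n-n^0\rangle^{2|a|}\big),\qquad O\big(\langle n'-n\rangle^{-k}\langle n^0_i\rangle^{-k'}\langle n-n^0\rangle^{2|a|+k'}\big)$$
for all $k,k'$.

Duhamel's formula writes $\partial^ae^{\mathrm itA}$ and $\partial^a[U,e^{\mathrm itA}]$ as finite sums of integrals of products of these operators and exponentials. In a block starting at $n^0$, each factor $\langle n-n^0\rangle$ is bounded by the product of the preceding steps $\langle n'-n\rangle$. So it is absorbed by the off-diagonal decay. This proves the claim.

Fourier inversion now gives $g(X)\in\mathfrak A$ for $g\in C_c^\infty(\mathbb R)$. If $b\in\mathfrak B$ is invertible on $\mathbb H$, then $b^{-1}=g(b^*b)b^*\in\mathfrak B$ for a suitable $g$. An inverse-closed Fréchet algebra, continuously included in a C\*-algebra, is stable under holomorphic functional calculus, and so are its matrix algebras [Sc].

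(b) Let $b=\pi_0(X)$ and $f(n,p)=\operatorname{Tr}X_0(n,p)$. Let $\Delta_i$ be the forward difference in $n_i$, and $M_i$ the corresponding integer $M$ of §4. Since $\dim Y_j=\binom{M_i}j$, the supertrace of $Z=X_0^\sharp(n,p)$ is $\Delta_i^{M_i}f(n-M_i\epsilon_i,p)$. Since $U$ is odd,
$$\operatorname{Str}Z=\operatorname{Str}\big(Z(1-U^2)\big)+\tfrac12\operatorname{Str}\big([Z,U]U\big).$$
Hence $\Delta_i^{M_i}f=O(\langle n_i\rangle^{-k}\langle n\rangle^d)$ for all $k$. The same holds for all $\vartheta$-derivatives. Taking geometric means, a product of several of these difference operators applied to $f$ decays rapidly in all the corresponding variables.

Let $\Sigma_i$ denote summation from $n_i$ to $\infty$, and put $\mathsf E_i=(-\Sigma_i)^{M_i}\Delta_i^{M_i}$. Then $\Delta_i^{M_i}(1-\mathsf E_i)=0$, and
$$f=\sum_{I\subset\{1,\dots,2r\}}\ \prod_{i\in I}\mathsf E_i\prod_{j\notin I}(1-\mathsf E_j)\,f .$$
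The term indexed by $I$ is a polynomial in the $n_j$, $j\notin I$. Its coefficients decay rapidly in the remaining variables, with all $\vartheta$-derivatives. Interpolating by bump functions makes them tame in those variables and $p$ jointly. So $f(n,\ell(n))\in\mathcal S$. ∎

We can now finish the proof. By Lemma 6(a), $\mathcal A\subset\Pi\mathfrak B\Pi$. Let $\mathcal E$ be the algebra generated by $\mathcal A$ and $D$. Since $[n_i,\mathfrak B]\subset\mathfrak B$, every $X\in\mathcal E$ is a polynomial in the $n_i$ with coefficients in $\mathfrak B$. Lemma 6(b), restricted to $\mu=\lambda+\sigma$, gives
$$\operatorname{Tr}(X|D|^{-s})=\sum_\sigma\sum_\lambda f_\sigma(\lambda)\,Q_\sigma(\lambda)^{-s/2},\qquad f_\sigma\in\mathcal S.\tag{13}$$
Here $\sigma$ runs over the finitely many weights of $S$, so Lemma 1(a) applies.

For a regular triple one has the asymptotic expansion [CM, Appendix B]
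$$|D|^zT\sim\sum_k\binom{z/2}kT^{(k)}|D|^{z-2k}.$$
So every $b\in\mathcal B$ is a finite sum of operators $X|D|^{-j}$, with $X\in\mathcal E$ and $j\in\mathbb N$, modulo an operator of arbitrarily negative order. The remainder contributes a bounded holomorphic function on an arbitrarily large right half-plane. Finally, $\zeta_b$ is holomorphic for $\operatorname{Re}s>d$, because $b$ is bounded and $D$ is isospectral to the Dirac operator of $G$. This proves Theorem A. ∎

## 7. Proof of Theorem B

For $r=1$ take $b=1$. Assume $r\ge2$.

### Invariant operators

Let $\mathcal M$ be the algebra of families $X_\lambda\in\operatorname{End}_{G_q}(V_\lambda\otimes S)$. They act on $\mathcal H$ and on the spaces $H_\lambda$.

Call $X\in\mathcal M$ *admissible of degree $k$* if it has the following two properties.

- On closed cones avoiding the walls and finitely many other hyperplanes, $X^0(\lambda)=L_\lambda^0X_\lambda(L^0_\lambda)^{-1}$ has a complete asymptotic expansion in smooth homogeneous functions of degrees $k,k-1,\dots$.
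- The degree $k$ term $X^\infty$, its *leading part*, is rational with denominator a product of roots.

By (8), $D$ and $D^2$ are admissible, with leading parts $-\gamma(\lambda)$ and $|\lambda|^2$.

Let $(\mathsf v_{ba})$ be the unitary matrix of coefficients of a module $V$ in a weight basis. Let $\varrho_a$ be the weights of the normalised quantum trace $\operatorname{tr}_V$. We use the Markov operator, as in [I],
$$\mathsf M_V(X)=\sum_{a,b}\varrho_a\,\mathsf v_{ba}^*X\mathsf v_{ba}.$$
By unitarity of $(\mathsf v_{ba})$, it acts on $V_\lambda\otimes S$ as $(\operatorname{tr}_V\otimes\iota)(X_{V\otimes V_\lambda})$, where $X$ is extended naturally to reducible modules. In particular $\mathsf M_V$ preserves $\mathcal M$.

On a closed subcone of the open chamber, write $\approx$ for equality up to an exponentially small error. Put $\hat X=LXL^{-1}$. By (5), standard functions commute with $\operatorname{End}S$ up to such errors. So, by (4) and (6), moving $X$ past the part $\mathsf v^\nu_{ba}$ of $\mathsf v_{ba}$ that shifts $\lambda$ by $\nu$ replaces $\hat X(\lambda)$ by $\hat X(\lambda+\nu)$.

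The sum $\sum\varrho_a\mathsf v_{ba}^{\nu*}\mathsf v_{ba}^\nu$ is the partial quantum trace of an isotypic projection. Deep in the chamber it equals
$$\frac{\dim V[\nu]\,\dim_qV_{\lambda+\nu}}{\dim_qV\,\dim_qV_\lambda}\approx m_V(\nu):=\frac{\dim V[\nu]\,q^{-2(\rho,\nu)}}{\dim_qV}.$$
Conjugating by $I(\lambda)$, we obtain
$$\mathsf M_V(X)^0(\lambda)\approx\sum_\nu m_V(\nu)\,K_\nu(\lambda)^{-1}X^0(\lambda+\nu)K_\nu(\lambda).$$

The symbols $K_\nu$ have complete expansions off finitely many hyperplanes, by Taylor's formula in the reciprocals of their linear forms. So, by (7), if $X$ is admissible of degree $k$, then $\mathsf M_V(X)-X$ is admissible of degree $k-1$. Its leading part is $\nabla_{\eta_V}X^\infty$, where
$$\nabla_\eta=\partial_\eta-\hbar[\mathsf A_\eta,\cdot\,],\qquad\eta_V=\sum_\nu m_V(\nu)\,\nu .$$
The vectors $\eta_V$ span $\mathfrak h^*$. Indeed, they are the logarithmic gradients of the characters at $q^{-2\rho}$. The Jacobian of the fundamental characters is a nonzero multiple of the Weyl denominator, which does not vanish there.

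Let $\Sigma$ be the set of leading parts of admissible elements of the algebra $\mathcal E\cap\sum_{j\ge0}\mathcal B|D|^j$. It is closed under products, linear combinations in a fixed degree, and all $\nabla_\eta$. That algebra contains $\mathsf M_V(D)-D$ and $\mathsf M_V(D^2)-D^2$, since $[D^2,a]=\delta^2(a)+2\delta(a)|D|$. So $\Sigma$ contains all linear functions of $\lambda$, and all $\nabla_\eta\gamma(\lambda)$.

Equivariance of $\gamma$ gives
$$[F_\alpha E_\alpha,\gamma(\eta)]=(\eta,\alpha)\,\mathsf Y_\alpha,\qquad\mathsf Y_\alpha=\gamma(F_\alpha)E_\alpha-F_\alpha\gamma(E_\alpha).$$
Hence $[\mathsf A_\eta,\gamma(\lambda)]=[\sum_\alpha F_\alpha E_\alpha,\gamma(\eta)]$. This vanishes by (1), because $S$ is a multiple of $V_\rho$. Thus $\gamma(\eta)\in\Sigma$. Applying $\nabla_{\omega_j}$ to $\gamma(\omega_j)$, and using $\hbar\ne0$, we find the skew-adjoint elements
$$B_j=\sum_{\alpha>0}\frac{(\omega_j,\alpha)^2}{(\lambda,\alpha)}\,\mathsf Y_\alpha\in\Sigma .$$

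### A nonzero product

Number the simple roots so that each set $\{j,\dots,r\}$ is connected in the Dynkin diagram. Then each $\beta_j=\alpha_j+\dots+\alpha_r$ is a root. The *level* of a root is the largest index in its support.

For every ordering of the coordinates, $\lambda_jB_j$ is analytic at $x=0$ in the variables of §3. For the ordering $\lambda_r>\dots>\lambda_1$, its value there is
$$Z_j=\sum_{\alpha>0\text{ of level }j}(\omega_j,\alpha)\,\mathsf Y_\alpha .$$

**Lemma 7.** *The product $Z_1\cdots Z_{r-1}$ is nonzero on $S$.*

*Proof.* We compute in $\Lambda\mathfrak g$, the associated graded of the Clifford algebra. Let $\Xi\in\Lambda^3\mathfrak g$ be the Cartan tensor, and write $E_{-\alpha}=F_\alpha$. The spin action of $x\in\mathfrak g$ has top part a fixed nonzero multiple of $\iota_x\Xi$.

So, up to a nonzero constant, the top part of $Z_j$ is the image of $\Xi$ under a derivation. This derivation multiplies $E_\beta$ by $(\omega_j,\beta)$ if $\beta$ has level $j$. It kills $\mathfrak h$ and the other root vectors.

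The terms $h\wedge E_\beta\wedge E_{-\beta}$ of $\Xi$ are killed. The other terms are $E_\beta\wedge E_{\beta'}\wedge E_{\beta''}$ with $\beta+\beta'+\beta''=0$, and all of these occur. If all three levels are at most $j$, the multiplier is $(\omega_j,\beta+\beta'+\beta'')=0$. Otherwise two of the roots have level greater than $j$, and the term survives exactly when the third has level $j$.

In the wedge product of these top parts, consider the monomial
$$\bigwedge_{j<r}E_{-\alpha_j}\wedge E_{-\beta_{j+1}}\wedge E_{\beta_j}.$$
Its factors are distinct. Its only root of level $j<r$ is $-\alpha_j$, which must therefore come from $Z_j$. The other two roots from $Z_j$ have level $r$ and sum to $\alpha_j$, so they are $\beta_j$ and $-\beta_{j+1}$. The monomial thus arises exactly once, and its coefficient is nonzero.

So $Z=Z_1\cdots Z_{r-1}$ is nonzero in the Clifford algebra. Then $Z^*Z$ is a nonzero even element, and the even subalgebra acts faithfully on $S$. ∎

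### The pole

Put
$$B=B_1\cdots B_{r-1},\qquad \mathsf s=\lambda_1\cdots\lambda_{r-1}\,B^*B\in\Sigma,\qquad\varpi(\lambda)=\prod_{\alpha>0}\frac{(\lambda,\alpha)}{(\rho,\alpha)} .$$
Write $y=(\lambda_1,\dots,\lambda_{r-1})$. Choose a monomial $y^a$ of least total degree occurring in $\varpi(y,1)^2$. For a large integer $N$, choose an admissible $X\in\mathcal E\cap\sum_j\mathcal B|D|^j$ with leading part
$$X^\infty=\lambda_r^N\,\nabla_{\omega_1}^{a_1}\cdots\nabla_{\omega_{r-1}}^{a_{r-1}}\mathsf s .$$
Let $k$ be its degree. Commutators have trace zero, so $\operatorname{tr}_SX^\infty=\lambda_r^N\partial_y^a\operatorname{tr}_S\mathsf s$.

For this $X$, the function $f_\sigma$ in (13) equals $\dim V_\lambda\dim V_{\lambda+\sigma}\operatorname{tr}_{S[\sigma]}X^0(\lambda)$ deep in the chamber. Since $\varpi^2$ has degree $d-r$, Lemma 1(b) shows that the coefficient of $(s-k-d)^{-r}$ in $\operatorname{Tr}(X|D|^{-s})$ is
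$$\sum_{\text{orderings}}\mathrm{CT}\big(\lambda_1\cdots\lambda_r\,\varpi^2\,|\lambda|^{-k-d}\,\lambda_r^N\,\partial_y^a\operatorname{tr}_S\mathsf s\big).$$

The dependence on $N$ is through the factor $(\lambda_r/|\lambda|)^N$. If $\lambda_r$ is not the largest coordinate, this factor is divisible by $x_1^N$. Those orderings contribute zero when $N$ is large.

For the other orderings, put $\lambda_r=1$. The constant term is then the coefficient of $(y_1\cdots y_{r-1})^{-1}$ in a Laurent series in $y$. That coefficient vanishes on derivatives, so we may integrate by parts. The contribution becomes
$$(-1)^{|a|}\,\mathrm{CT}\Big(\big\|(\lambda_1B_1)\cdots(\lambda_{r-1}B_{r-1})\big\|_{\mathrm{HS}}^2\cdot\partial_y^a\big(\varpi^2|\lambda|^{-k-d}\big)\Big).$$

Both factors are analytic at $x=0$, so the constant term is the product of their values there. By the choice of $a$, the second value is nonzero, and it does not depend on the ordering. The first value is nonnegative. By Lemma 7, it is positive for the ordering $\lambda_r>\dots>\lambda_1$.

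Thus $\operatorname{Tr}(X|D|^{-s})$ has a pole of order $r$. Write $X=\sum_jb_j|D|^j$, a finite sum with $b_j\in\mathcal B$. Then at least one $\zeta_{b_j}$ has a pole of order $r$. ∎
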